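\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\BB{\mathbb B}
\def\kf{\mathfrak k}
\def\p{\partial}
\def\ep{\epsilon}
\def\Kc{\mathcal K}
\def\Rc{\mathcal R}
\def\Ms{\mathsf M}
\def\tb{\mathbf t}
\def\ab{\mathbf a}
\numberwithin{equation}{section}

\begin{document}

\title{The Yang-Mills heat equation with the Maxwell vacuum as initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
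Solutions to the Yang-Mills heat equation over the three dimensional torus are constructed from the ground state of the free quantized gauge field. This random initial data has Sobolev regularity just below $-1$ and is critical under scaling. We show that the flow is asymptotically free. When the mollified data is multiplied by a coupling constant, tuned so as to vanish at a specific logarithmic rate, the solutions converge modulo gauge transformations, for all positive times, to a smooth non-flat solution of the full nonlinear equation. The limits do not depend on the mollifier, and their initial behavior is computed. This holds for all but finitely many compact simple groups, and for every compact simple group if the covariance is damped by a suitable power of a logarithm. For the four dimensional Gaussian free field the coupling runs in the opposite direction.
\end{abstract}

\tableofcontents

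\section{Introduction}

Let $K$ be a compact Lie group with Lie algebra $\kf$, and let $A(t)=\sum_jA_j(t,x)dx^j$ be a time dependent $\kf$ valued 1-form on a flat torus $M$, with curvature $B=dA+A\wedge A$. The Yang-Mills heat equation
\begin{equation}\label{ymh}
\p_tA=-d_A^*B
\end{equation}
is the gradient flow of the magnetic energy. It commutes with the gauge transformations $A\mapsto A^g=g^{-1}Ag+g^{-1}dg$. Charalambous and Gross \cite{CG} proposed to use it as a gauge invariant regularization in quantum field theory. A quantized gauge field at a fixed time is a distribution on three dimensional space, and has no holonomy. If the flow could be started from it, the Wilson loops of $A(t)$, $t>0$, would be well defined observables. With this aim Gross \cite{G} solved \eqref{ymh} in three dimensions for initial data in the critical Sobolev space $H_{1/2}$.

The fields for which the construction is intended are much rougher. The ground state of the free theory, the Maxwell vacuum, is a Gaussian divergence free 1-form $X$ with covariance proportional to $(-\Delta)^{-1/2}$. The $H_{1/2}$ norm is its Cameron-Martin norm, and its samples are not even in $H_{-1}$. Over $\R^3$ the law of $X$ is invariant under the same scaling as \eqref{ymh}. The nonlinear terms therefore do not become weaker at short distances, and no finite number of Picard iterations removes the singularity.

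In this paper we construct the flow from $X$. Let $X_\ep$ be a mollification of $X$ at scale $\ep$ and, to be specific, let $K=SU(N)$ with $N$ fixed and large. We will find constants $\lambda_\ep$ with
\[
\lambda_\ep^2\sim\frac{3\pi^2}{N\log(1/\ep)}
\]
such that the solutions with initial data $\lambda_\ep X_\ep$ converge, modulo gauge transformations, to a smooth solution $A$ of \eqref{ymh} over $(0,\infty)$. Although $\lambda_\ep\to0$, the limit is not flat. Its mean energy density satisfies
\[
\frac1{|M|}\int_M|B(t)|^2dx\sim\frac{3(N^2-1)}{4N}\,\frac1{t^2\log(1/t)}\qquad\text{as }t\downarrow0,
\]
and in a suitable gauge $X$ is recovered from $A(t)$ as $t\downarrow0$ after a logarithmic rescaling. The proof has the following components.

{\it The running coupling.} As in \cite{G}, we first solve the strictly parabolic augmented equation of Zwanziger, Donaldson and Sadun (ZDS). Its solution is close to $Z(t)e^{t\Delta}X$ for a nonrandom number $Z(t)$, which obeys $tZ'\approx\beta Z^3$. For divergence free data in dimension $d$ the coefficient $\beta$ is a positive multiple of $4-d$. In three dimensions, therefore, the short wave fluctuations amplify the long waves. An amplitude that vanishes with $\ep$ at time $\ep^2$ can grow to a prescribed value at time one.

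{\it Averaging.} Under an increase of scale by a factor $L$, a connection form is multiplied by $L$, while averages of $X$ decrease like $L^{-1}$. We show that a nearly local function of $X$ has averages which decrease strictly faster, once a multiple of the heat flow of $X$ has been subtracted. Thus $Z$ is the only quantity that has to be tuned. The estimate is needed with exponential tails, and these are obtained from the Brascamp-Lieb inequality. No perturbation series is summed.

{\it Large fields.} At time $t$ there are $t^{-3/2}$ cells of side $\sqrt t$. In each of them the field is large with probability about $\exp(-\text{const}/Z(t)^2)$, which is only a power of $t$. We solve a truncated equation first, and keep the constant in this exponent independent of the group. Since $\beta$ is proportional to the dual Coxeter number of $K$, the truncation can be removed when this number is large.

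The flow from Gaussian initial data was first constructed by Cao and Chatterjee \cite{CC1,CC2} and by Chandra, Chevyrev, Hairer and Shen \cite{CCHS}. They treat data like the three dimensional Gaussian free field, of regularity just below $-1/2$, which belongs to a theory in three space-time dimensions. Chevyrev and Mirsajjadi \cite{CM1} extended this to the whole subcritical range, that is, to regularity above $-1$, and pointed out that the critical case should require the specific structure of the equation. See also \cite{CM2}. The critical case is the one that belongs to four space-time dimensions, and it is the subject of this paper.

Critical random initial data have been studied for scalar reaction-diffusion equations in two dimensions by Gabriel, Rosati and Zygouras \cite{GRZ} and by Castillo and Dunlap \cite{CD}. There the limit is Gaussian, with an amplitude determined by an ordinary differential equation. The dominant role of the first Wiener chaos was identified in \cite{GRZ}. Theorem \ref{thmweak} below is the Yang-Mills analog of those results. Our main theorem concerns the point at which the amplitude diverges and a nonlinear limit appears. A transition of this kind is known for the linear stochastic heat equation in the plane \cite{CSZ}.

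The division into one marginal parameter and a contracting remainder, with the parameter prescribed at the largest scale, is the standard scheme of the renormalization group. See \cite{GK} for an asymptotically free field theory and \cite{BKL,Ku} for parabolic equations. In lattice gauge theory L\"uscher \cite{Lu} has used the quantity $t^2\langle|B(t)|^2\rangle$ to define a running coupling.

\section{Statement of results}

\subsection{The initial data}

\begin{notation}{\rm
Let $M=(\R/2\pi\mathbb Z)^d$ with $d\ge3$. Let $K$ be a compact connected matrix group whose Lie algebra $\kf$ is simple, of dimension $n$. The invariant inner product on $\kf$ is normalized so that the bracket has norm one as a bilinear map. If $\tb_1,\dots,\tb_n$ is an orthonormal basis then
\begin{equation}\label{cas}
\sum_a[\tb_a,[\tb_a,\,\cdot\,]]=-h\,I,
\end{equation}
where $h$ is the dual Coxeter number. For $SU(N)$ one has $h=N$, and only finitely many groups have $h$ below a given bound. We regard 1-forms as functions into $V=\R^d\otimes\kf$, and write $|B|^2=\sum_{i<j}|B_{ij}|^2$.
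}\end{notation}

\begin{definition}{\rm (Critical Gaussian fields)
Fix $\xi\ge0$ and $0\le\gamma<1/2$. Put
\[
m(r)=\big(\log(e+1/r)\big)^{-\gamma},\qquad\Lambda(r)=\big(\log(e+1/r)\big)^{1-2\gamma}.
\]
Let $X=\sum_aX^a\tb_a$, where the $X^a$ are independent, centered, stationary, $\R^d$ valued Gaussian distributions on $M$ with covariance
\begin{equation}\label{cov}
\Gamma(x)=(2\pi)^{-d}\sum_{0\ne k\in\mathbb Z^d}e^{ik\cdot x}S(k),\qquad
S(k)=\frac{m(1/|k|)^2}{|k|^{d-2}}\Big(I-(1-\xi)\frac{k\otimes k}{|k|^2}\Big).
\end{equation}
}\end{definition}

For $d=3$ and $\xi=\gamma=0$, the field $X/\sqrt2$ is the Maxwell vacuum in the Coulomb gauge, with the constant modes omitted. For $d=4$, $\xi=1$ and $\gamma=0$, $X$ is the Gaussian free field. In every case $X$ lies almost surely in $H_s$ for all $s<-1$ and not in $H_{-1}$. A reader interested only in these two examples may put $m=1$ throughout. In general we have
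\begin{equation}\label{slow}
1\le m(r')^2/m(r)^2\le1+\log(r'/r)\qquad\text{for }r\le r'.
\end{equation}

For a function $\varphi$ on $\R^d$ write $\varphi_\ell=\ell^{-d}\varphi(\cdot/\ell)$. Fix a bounded subset $\Rc$ of the Schwartz space consisting of real radial functions with integral one. Our initial data will be
\begin{equation}\label{data}
\lambda_\ep\,\rho_\ep*X,\qquad\rho\in\Rc,\quad\lambda_\ep\ge0 .
\end{equation}

\subsection{Main theorem}

By R\aa de's theorem \cite{Ra} (see also \cite{CC1}), when $d=3$ every smooth initial value gives rise to a unique smooth solution of \eqref{ymh} over $[0,\infty)$. Denote by $A_\ep$ the solution with initial value \eqref{data}. Convergence in $C^\infty$ will mean locally uniform convergence of all derivatives.

\begin{theorem}\label{thmmain}
Let $d=3$ and $\xi=0$. There is a constant $h_0$, depending only on $\Rc$, such that the following holds whenever
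\begin{equation}\label{hcond}
h\ge(1-2\gamma)h_0 .
\end{equation}
There is a number $\theta_*>0$ and, for each $\theta\in(0,\theta_*]$, a smooth solution $A^\theta$ to \eqref{ymh} over $(0,\infty)\times M$, which is a measurable function of $X$ and has the following properties.

1$)$ For each $\rho\in\Rc$ there are nonrandom couplings $\lambda_\ep=\lambda_\ep(\theta)$ with
\begin{equation}\label{bare}
\lim_{\ep\downarrow0}\lambda_\ep^2\,\big(\log(1/\ep)\big)^{1-2\gamma}=\frac{3\pi^2(1-2\gamma)}h,
\end{equation}
and smooth, time independent, random gauge functions $g_\ep$, such that $A_\ep^{g_\ep}\to A^\theta$ in $C^\infty((0,\infty)\times M)$ in probability.

2$)$ For each $t>0$ and each piecewise smooth loop, the Wilson loop variable of $A_\ep(t)$ converges in probability to that of $A^\theta(t)$.

3$)$ The curvature $B^\theta$ of $A^\theta$ satisfies, in probability,
\begin{equation}\label{energy}
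\lim_{t\downarrow0}\ t^2\log(1/t)\,\frac1{|M|}\int_M|B^\theta(t)|^2dx=\frac{3(1-2\gamma)\,n}{4h}.
\end{equation}
\end{theorem}

\begin{remark}{\rm (Scope)
For the exact vacuum, $\gamma=0$, condition \eqref{hcond} holds for all but finitely many groups. For any given group it holds for all $\gamma$ in an interval $[\gamma_0,1/2)$. We have not computed $h_0$, and the exact vacuum for $SU(2)$ or $SU(3)$ remains open. The condition is used only in Section \ref{secremove}. The couplings $\lambda_\ep(\theta)$ are fixed by the renormalization condition in Definition \ref{defbare}, and \eqref{bare} gives only their leading term. The theorem concerns the free ground state. It makes no assertion about the interacting one.
}\end{remark}

\subsection{The augmented equation}

The augmented equation is $\p_tC=-d_C^*B_C-d_Cd^*C$. With summation over repeated indices it reads
\begin{equation}\label{aug}
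\p_tC_i=\Delta C_i+[C_j,\,2\p_jC_i-\p_iC_j]+[C_j,[C_j,C_i]].
\end{equation}
Denote by $C_\ep$ its maximal smooth solution with initial value \eqref{data}. Define
\begin{equation}\label{defb}
b=\frac{h\,\omega_d}{1-2\gamma}\Big(\frac{(d-1)(4-d)}d-\xi\Big),\qquad\omega_d=\frac{|S^{d-1}|}{(2\pi)^d}.
\end{equation}
Thus $b>0$ exactly when $d=3$ and $\xi<2/3$. In the next two theorems $\mu_0>0$ is a constant which depends only on $d,\xi$ and $\Rc$, and not on $K$ or $\gamma$.

\begin{theorem}\label{thmaug} $($Critical coupling$)$
Suppose that $b\ge1/\mu_0$. There are a number $\theta_*>0$ and, for $0<\theta\le\theta_*$ and $\rho\in\Rc$, couplings $\lambda_\ep(\theta)$ with $b\lambda_\ep(\theta)^2\Lambda(\ep)\to1$ for which the following hold.

a$)$ There are a random time $T>0$, with $\PP(T<\tau)=O(\tau)$, and a smooth solution $C^\theta$ to \eqref{aug} over $(0,T]$, both measurable functions of $X$ not depending on $\rho$, such that $C_\ep$ exists over $[0,T]$ with probability tending to one, and $C_\ep\to C^\theta$ in $C^\infty((0,T]\times M)$ in probability.

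b$)$ As $t\downarrow0$, $\big(b\Lambda(\sqrt t)\big)^{1/2}C^\theta(t)\to X$ in probability when paired with any smooth form.

c$)$ If $\theta\ne\tilde\theta$ then, with positive probability, $C^\theta$ and $C^{\tilde\theta}$ agree on no interval $(0,\tau)$. For arbitrary couplings $0\le\lambda_\ep\le\lambda_\ep(\theta_*)$, every sequence $\ep\downarrow0$ has a subsequence along which a$)$ holds for some $\theta\in[0,\theta_*]$, where $C^0=0$.
\end{theorem}

\begin{theorem}\label{thmweak} $($Weak coupling$)$
Let $d\ge3$, $\xi\ge0$ and $K$ be arbitrary. Suppose that $\lambda_\ep^2\Lambda(\ep)\to\mu\in(0,\mu_0]$ and that $b\mu<1$. Then $C_\ep$ exists over $[0,1/2]$ with probability tending to one and, for $0<t\le1/2$,
\[
\lambda_\ep^{-1}C_\ep(t)\to(1-b\mu)^{-1/2}e^{t\Delta}X\qquad\text{in }L^2(M),\text{ in probability}.
\]
\end{theorem}

In particular the constant in \eqref{bare} is sharp, in the sense that any smaller positive constant gives the limit zero. For the four dimensional free field $b=-h/8\pi^2$, and the nonlinearity screens the initial data.

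\section{Quasi-local fields}\label{secql}

\subsection{Notation and statement}

\begin{notation}{\rm (Constants)
The letter $c$ denotes constants that depend only on $d,\xi$ and $\Rc$. Constants denoted $c_*$ may depend also on $K$ and $\gamma$. Neither kind depends on $\ep$, on the coupling, or on the exponent $p$. A \emph{test function} $\varphi$ is an element of a bounded subset of the Schwartz space, on which constants may depend. Every such subset that we use is determined by $d$ and $\Rc$.
}\end{notation}

\begin{notation}{\rm (Quasi-local norms)
A \emph{field} is a random function $F(x)=F(x;X)$, with values in a Euclidean space, such that $F(x;X)=F(0;X(\cdot+x))$. We write $\|F\|_p$ for the $L^p(\PP)$ norm of $|F(0)|$. Let $H(x,r)\subset L^2(\PP)$ be the closed span of the pairings $X(f)$ with smooth forms $f$ supported in the open ball $\BB(x,r)\subset M$. Let $(E_rF)(x)$ be the conditional expectation of $F(x)$ given $H(x,r)$. We say that $F$ has \emph{range} $r$ if $E_rF=F$. With $\kappa=d+4$ and $0<\ell\le1$, define
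\begin{equation}\label{norm}
\|F\|_{\ell,p}=\|F\|_p+\sup_{r>0}\,(r/\ell)^\kappa\|F-E_rF\|_p,\qquad2\le p\le\infty .
\end{equation}
This decreases as $\ell$ increases. Let $\bar\ell$ be the power of two in $[\ell,2\ell)$. The \emph{layers} of $F$ at scale $\ell$ are
\[
F_0=E_{\bar\ell}F,\qquad F_j=E_{2^j\bar\ell}F-E_{2^{j-1}\bar\ell}F,\quad j\ge1 .
\]
At most $c\log(e/\ell)$ of them are nonzero, and their sum is $F$. The projection onto the $j$th Wiener chaos is denoted $\Pi_j$. It commutes with $E_r$ and with convolutions. See \cite{J} for this and the other standard facts about Wiener chaos used below.
}\end{notation}

\begin{notation}{\rm (The coefficient $z$)
A field with values in $V$, or in $W=V\oplus(\R^d\otimes V)$, is \emph{symmetric} if, as a function of $X$, it is equivariant under $\mathrm{Ad}\,K$ and under signed permutations of the coordinates. These transformations preserve the law of $X$. A symmetric field has mean zero, because $\mathrm{Ad}\,K$ fixes no nonzero vector.

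If $F$ is symmetric, $V$ valued and square integrable, then $\Pi_1F$ is obtained from $X$ by a Fourier multiplier. By Schur's lemma it acts only on the factor $\R^d$. So it is given by linear maps $\Ms_F(k)$ from the complexified range of $S(k)$ into $\mathbb C^d$. Equivariance under reflections and permutations shows that there is a real number $z(F)$ such that
\begin{equation}\label{defz}
\Ms_F(\pm e_i)e_j=z(F)e_j\qquad\text{for all }i\ne j .
\end{equation}
Clearly $z(e^{t\Delta}F)=e^{-t}z(F)$. Writing $X_t=e^{t\Delta}X$, we have $z(X_t)=e^{-t}$.
}\end{notation}

\begin{theorem}\label{thmavg} $($Averaging$)$
Let $G$ be a symmetric $V$ valued field with $z(G)=0$. Let $\varphi$ be a test function and let $1\le L\le1/\ell$. Then
\begin{equation}\label{avg2}
\|\varphi_{L\ell}*G\|_{L\ell,2}\le cL^{-3/2}\|G\|_{\ell,2}.
\end{equation}
If $\|G\|_{\ell,p}\le p+n$ for all $p\in[2,\infty)$, then for all such $p$
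\begin{equation}\label{avgp}
\|\varphi_{L\ell}*G\|_{L\ell,p}\le L^{-17/16}(cp+c_*).
\end{equation}
\end{theorem}

What matters is that both exponents exceed one, and that the two constants $c$ do not depend on the group. We prepare for the proof with five lemmas.

\subsection{Properties of the norms}

A smooth cutoff splits a test function, for any $R\ge1$, as
\begin{equation}\label{split}
\varphi=\varphi^{in}+\varphi^{out},
\end{equation}
where $\varphi^{in}$ is supported in $\{|x|<R/2\}$ and both $\varphi^{in}$ and $R^\kappa\varphi^{out}$ are test functions, uniformly in $R$.

\begin{lemma}\label{lemnorm}
a$)$ If $F'$ has range $r$ then $\|F-E_rF\|_p\le2\|F-F'\|_p$. Also $\|F\|_{\ell,p}\le c\ell^{-\kappa}\|F\|_p$.

b$)$ The layers satisfy $\|F_j\|_p\le c2^{-j\kappa}\|F\|_{\ell,p}$. Conversely, if $G^{(j)}$ has range $2^j\bar\ell$ and $\|G^{(j)}\|_p\le2^{-j\kappa}$ for $j\ge0$, then $\|\sum_jG^{(j)}\|_{\ell,p}\le c$.

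c$)$ If $\Phi$ is bilinear, of norm at most one, and $1/p=1/p_1+1/p_2$, then $\|\Phi(F,G)\|_{\ell,p}\le c\|F\|_{\ell,p_1}\|G\|_{\ell,p_2}$.

d$)$ $\|\phi*F\|_{\ell,p}\le c\|F\|_{\ell,p}\int_{\R^d}|\phi(y)|(1+|y|/\ell)^\kappa dy$.

e$)$ For a test function $\varphi$, $\|\ell\,\varphi_\ell*X\|_{\ell,p}\le c\,m(\ell)\sqrt{p+n}$.
\end{lemma}

\begin{proof}
The operator $E_r$ is a contraction, and it is the identity when $r$ exceeds the diameter of $M$. This gives a), and b) follows by summing a geometric series. For c), apply a) with $F'=\Phi(E_rF,E_rG)$. If $|y|\le r/2$ then $(E_{r/2}F)(\cdot-y)$ has range $r$. Hence $\|F(\cdot-y)\|_{\ell,p}\le c(1+|y|/\ell)^\kappa\|F\|_{\ell,p}$, which gives d).

By \eqref{cov} and \eqref{slow}, each of the $n$ independent Gaussian vectors $\varphi_\ell*X^a(0)$ has second moment at most
\begin{equation}\label{var}
c\sum_k|\hat\varphi(\ell k)|^2|S(k)|\le c\,m(\ell)^2\ell^{-2}.
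\end{equation}
This bounds $\|\ell\varphi_\ell*X\|_p$ as required in e), and also the supremum in \eqref{norm} over $r\le\ell$. For $r=R\ell\ge\ell$, note that $\varphi^{in}_\ell*X$ has range $r$ and apply the same bound to $R^\kappa\varphi^{out}$.
\end{proof}

\subsection{Gaussian estimates}

\begin{lemma}\label{lemext} $($Extension$)$
Let $r\le1$ and let $f$ be a smooth vector field supported in $\BB(x,r)$. Let $\psi$ be a smooth vector field on $\BB(x,2r)$, divergence free in case $\xi=0$. Then
\[
\Big|\int f\cdot\psi\Big|\le\frac{c\,r}{m(r)}\,\|X^a(f)\|_{L^2(\PP)}\,[\psi],\qquad
[\psi]:=\max_{|\alpha|\le d}r^{|\alpha|}\sup_{\BB(x,2r)}|\p^\alpha\psi| .
\]
\end{lemma}

\begin{proof}
Take $x=0$. Let $\chi$ be a cutoff at scale $r$ which equals one on $\BB(0,r)$ and is supported in $\BB(0,2r)$. If $\xi>0$, put $\tilde\psi=\p_1\big(\chi\int_0^{y_1}\psi(s,y_2,\dots,y_d)ds\big)$. If $\xi=0$, put $\tilde\psi_i=\p_j(\chi\Omega_{ij})$, where
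\[
\Omega_{ij}(y)=\int_0^1s^{d-2}\big(y_j\psi_i(sy)-y_i\psi_j(sy)\big)ds
\]
is antisymmetric and satisfies $\p_j\Omega_{ij}=\psi_i$. In both cases $\tilde\psi=\psi$ on $\BB(0,r)$ and $[\tilde\psi]\le c[\psi]$. Moreover $\tilde\psi$ has mean zero, and its $k$th Fourier coefficient $\tilde\psi_k$ lies in the range of $S(k)$. By the Schwarz inequality,
\[
\Big|\int f\cdot\tilde\psi\Big|^2\le c\|X^a(f)\|_{L^2(\PP)}^2\sum_{k\ne0}|k|^{d-2}m(1/|k|)^{-2}|\tilde\psi_k|^2 .
\]
By \eqref{slow} the weight is at most $cr^{2-d}m(r)^{-2}(1+r|k|)^{2d}$. By Parseval's identity $\sum_k(1+r|k|)^{2d}|\tilde\psi_k|^2\le cr^d[\psi]^2$.
\end{proof}

\begin{lemma}\label{lemmult} $($The linear part$)$
For a symmetric $V$ valued field $F$,
\begin{align}
|z(F)|&\le\frac{c\,\ell}{m(\ell)\sqrt n}\|F\|_{\ell,2},\label{z1}\\
|\Ms_F(k)-z(F)I|&\le\frac{c\,\ell}{m(\ell)\sqrt n}\ \ell|k|(1+\ell|k|)^d\,\|F\|_{\ell,2}.\label{z2}
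\end{align}
\end{lemma}

\begin{proof}
Suppose first that $F$ has range $r$. We claim that both inequalities hold with $r$ in place of $\ell$ and $\|F\|_2$ in place of $\|F\|_{\ell,2}$. For $r\ge1$ this follows from Parseval's identity, which gives $|\Ms_F(k)|\le cn^{-1/2}|k|^{d/2-1}m(1/|k|)^{-1}\|F\|_2$.

Let $r\le1$. A component $\Pi_1F_i^a(0)$ has norm at most $n^{-1/2}\|F\|_2$, and is an $L^2$ limit of variables $X^a(f)$ with $f$ supported in $\BB(0,r)$. For a unit vector $v$ in the range of $S(k)$, the $i$th component of $\Ms_F(k)v$ is the corresponding limit of $\int f\cdot ve^{ik\cdot y}dy$. Apply Lemma \ref{lemext} with $\psi=e_1e^{iy_2}$, and then with
\[
\psi(y)=ve^{ik\cdot y}-\sum_jv_je_je^{iy_{j+1}},\qquad y_{d+1}:=y_1 .
\]
Both are divergence free if $\xi=0$. The second vanishes at the origin, and so has $[\psi]\le cr|k|(1+r|k|)^d$. In view of \eqref{defz} the claim follows.

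In general, apply the claim to the layers of $F$, which are symmetric. The sum converges by Lemma \ref{lemnorm} b), since $m$ is nondecreasing and $\kappa>d+2$.
\end{proof}

\begin{lemma}\label{lemcor} $($Decorrelation$)$
Let $P_x$ be the orthogonal projection of the first chaos onto $H(x,r)$. Then
\begin{equation}\label{cor}
\|P_xP_y\|\le\Psi(|x-y|/r),\qquad\Psi(s):=c(1+s)^{-2}\log(e+s).
\end{equation}
If $L\ge1/2$ and $\phi$ is a function on $M$ with
\begin{equation}\label{phi}
\|\phi\|_{L^1(M)}\le1,\qquad\|\phi\|_{L^\infty(M)}\le(Lr)^{-d},
\end{equation}
then, for all $x$,
\begin{equation}\label{sums}
\int|\phi(y)|\Psi\Big(\frac{|x-y|}r\Big)dy\le\frac{c\log(e+L)}{L^2},\qquad
\int|\phi(y)|\Psi\Big(\frac{|x-y|}r\Big)^2dy\le\frac c{L^3}.
\end{equation}
\end{lemma}

\begin{proof}
Split $S$ into smooth dyadic pieces. By Poisson summation the piece with $|k|\sim2^j$ contributes at most $c_N2^{j(2+|\alpha|)}m(2^{-j})^2(1+2^j|x|)^{-N}$ to $\p^\alpha\Gamma(x)$, for every $N$. Summing over $j$ with the help of \eqref{slow} gives
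\[
|\p^\alpha\Gamma(x)|\le c\,m(|x|)^2|x|^{-2-|\alpha|},\qquad|\alpha|\le2d .
\]
In proving \eqref{cor} we may assume that $r\le1$ and $D:=|x-y|\ge8r$, and we need consider only one of the independent fields $X^a$. The covariance of $X^a(f)$ and $X^a(f')$ is $\iint f(x')\cdot\Gamma(x'-y')f'(y')\,dx'dy'$. The rows and columns of $\Gamma$ are divergence free if $\xi=0$. Applying Lemma \ref{lemext} in each variable we find $\|P_xP_y\|\le cr^2m(r)^{-2}m(D)^2D^{-2}$, and \eqref{cor} follows from \eqref{slow}. For \eqref{sums}, use the $L^\infty$ bound on $\phi$ where $|x-y|\le Lr$ and the $L^1$ bound elsewhere, and recall that $d\ge3$.
\end{proof}

We will use the geometric Brascamp-Lieb inequality of Ball and Barthe \cite{Ba,BCCT} in its Gaussian form. Let $H_1,\dots,H_N$ be closed subspaces of a Gaussian Hilbert space, with projections $P_i$, and let $a_i\ge0$ satisfy $\sum a_iP_i\le I$. If $f_i\ge0$ is measurable with respect to $H_i$, then
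\begin{equation}\label{BL}
\E\prod_if_i^{a_i}\le\prod_i(\E f_i)^{a_i}.
\end{equation}
The cited statement is the finite dimensional case with $\sum a_iP_i=I$, applied to $f_i$ times the Gaussian density. One passes to $\sum a_iP_i\le I$ by adjoining rank one projections with $f=1$, and to infinite dimensions by conditioning on finite dimensional subspaces of the $H_i$ and using Fatou's lemma. See \cite{CDP} for its use as a H\"older inequality for correlated Gaussian vectors.

\begin{lemma}\label{lemexp} $($Exponential moments$)$
Let $F$ be a real centered field of range $r$, and let $\phi$ satisfy \eqref{phi}. With $\nu=cL^{-2}\log(e+L)$ we have, for real $\tau$,
\[
\log\E e^{\tau\,\phi*F(0)}\le\nu^{-1}\max_\pm\log\E e^{\pm\tau\nu F(0)}.
\]
\end{lemma}

\begin{proof}
Divide $M$ into cubes of diameter less than $r$ with centers $y_i$, and let $\phi_i$ be the integral of $\phi(-\,\cdot)$ over the $i$th cube. The operator $\sum|\phi_i|P_{y_i}$ has the same norm as the block matrix $\big(|\phi_i\phi_j|^{1/2}P_{y_i}P_{y_j}\big)$. By Schur's test and Lemma \ref{lemcor} this is at most $\max_i\sum_j|\phi_j|\,\|P_{y_i}P_{y_j}\|\le\nu$.

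Apply \eqref{BL} with $a_i=|\phi_i|/\nu$ and $f_i=\exp(\tau\nu\,\mathrm{sgn}(\phi_i)F(y_i))$. Since $\sum a_i\le1/\nu$ and $\E f_i\ge1$, this proves the inequality for $\sum\phi_iF(y_i)$ in place of $\phi*F(0)$. Translations act continuously on $L^1(\PP)$, so these sums converge to $\phi*F(0)$ as the cubes shrink. Fatou's lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmavg}}

The periodization of $\varphi_{L\ell}$ has $L^1$ norm at most $c$ and supremum at most $c(L\ell)^{-d}$. We first prove \eqref{avg2} and \eqref{avgp} with $\|\cdot\|_2$ and $\|\cdot\|_p$ on the left.

{\it Second moments.} Since $z(G)=0$, \eqref{z2} and \eqref{slow} give
\begin{align*}
\|\varphi_{L\ell}*\Pi_1G\|_2^2
&\le c\|G\|_{\ell,2}^2\,\ell^4\sum_{k\ne0}|\hat\varphi(L\ell k)|^2(1+\ell|k|)^{2d}|k|^{4-d}\frac{m(1/|k|)^2}{m(\ell)^2}\\
&\le cL^{-4}\log(e+L)\|G\|_{\ell,2}^2 .
\end{align*}
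Let $F=(1-\Pi_1)G_j$, where $G_j$ is a layer of $G$. It has range $r=2^j\bar\ell$ and no component in the chaoses of order zero and one. Conditional expectation given $H(x,r)$ acts on each chaos as the corresponding tensor power of $P_x$. Hence $|\E\langle F(x),F(y)\rangle|\le\|P_xP_y\|^2\|G_j\|_2^2$. (This is the mechanism of the Breuer-Major theorem \cite{BM}.) By \eqref{sums},
\[
\|\varphi_{L\ell}*F\|_2\le c(2^j/L)^{3/2}\|G_j\|_2 ,
\]
the case $2^j>L$ being trivial. Summing over $j$ we find
\begin{equation}\label{plain2}
\|\varphi_{L\ell}*G\|_2\le cL^{-3/2}\|G\|_{\ell,2}.
\end{equation}

{\it Higher moments.} Assume that $\|G\|_{\ell,p}\le p+n$ for all $p$. Put $R=L^{1/3}$. Let $\chi$ be a fixed smooth even probability density supported in the unit ball, and define
\[
Y=\chi_{R\ell}*E_{R\ell}G .
\]
This field is centered and has range $2R\ell$. Moreover $\|Y\|_p\le p+n$ and, by \eqref{plain2} and \eqref{norm}, $\|Y\|_2\le c_*R^{-3/2}$. Since $\chi$ is even, $\varphi_{L\ell}-\varphi_{L\ell}*\chi_{R\ell}$ has $L^1$ norm at most $c(R/L)^2$. Therefore
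\begin{equation}\label{block}
\|\varphi_{L\ell}*(G-Y)\|_p\le c\big((R/L)^2+R^{-\kappa}\big)(p+n)\le cL^{-4/3}(p+n).
\end{equation}

Let $F=\langle v,Y\rangle$ for a unit vector $v\in V$. Since $(j+n)^j/j!\le e^{j+n}$, we have $\E e^{|F|/6}\le c_*$. For $|\tau|\le1/72$, H\"older's inequality gives
\[
\log\E e^{\tau F}\le\tau^2\,\E\big(F^2e^{|\tau F|}\big)\le\tau^2(\E F^2)^{5/6}\big(\E F^2e^{|F|/12}\big)^{1/6}\le c_*\tau^2R^{-5/2}.
\]
Lemma \ref{lemexp} now shows, with $\nu=cL^{-4/3}\log(e+L)$, that
\[
\log\E\exp\big(\tau\,\varphi_{L\ell}*F(0)\big)\le c_*\tau^2\nu L^{-5/6}\qquad\text{for }|\tau|\le1/(c\nu).
\]
By the usual passage from exponential moments to moments,
\[
\|\varphi_{L\ell}*F\|_p\le c_*\big(p\nu L^{-5/6}\big)^{1/2}+cp\nu\le L^{-17/16}(cp+c_*).
\]
Here we used $13/12>17/16$ and $c_*\sqrt p\le p+c_*^2$.

The unit sphere of $V$ has a $1/2$-net with at most $5^{dn}$ points, and the norm of a vector is at most twice its largest inner product with a point of the net. Hence
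\[
\|\varphi_{L\ell}*Y\|_p\le\|\varphi_{L\ell}*Y\|_{p+dn}\le10\sup_{|v|=1}\|\langle v,\varphi_{L\ell}*Y\rangle\|_{p+dn}\le L^{-17/16}(cp+c_*).
\]
By \eqref{block} the same bound holds for $\|\varphi_{L\ell}*G\|_p$.

{\it Locality.} It remains to bound the supremum in \eqref{norm} over $r=RL\ell$, where $R\ge1$ is now arbitrary. Use the splitting \eqref{split}. The field $\varphi^{in}_{L\ell}*E_{r/2}G$ has range $r$, and its distance from $\varphi_{L\ell}*G$ in $L^p$ is at most
\[
\|\varphi^{out}_{L\ell}*G\|_p+c(RL)^{-\kappa}\|G\|_{\ell,p}.
\]
Apply the bounds just proved to the test function $R^\kappa\varphi^{out}$, and use Lemma \ref{lemnorm} a). This proves the theorem.

\section{Solutions to a truncated equation}\label{sectrunc}

\subsection{The integral equation}

For a 1-form $C$ write $J_tC=(t^{1/2}C,\,t\nabla C)$, which takes values in $W$. Equation \eqref{aug} has the form
\begin{equation}\label{aug2}
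\p_tC=\Delta C+t^{-3/2}Q(J_tC),\qquad Q(u)=Q_2(u,u)+Q_3(u,u,u),
\end{equation}
where $Q_2$ and $Q_3$ are symmetric multilinear maps from $W$ to $V$. By the normalization of the bracket their norms are at most $c$. Since \eqref{aug} is autonomous we may, and will, impose the initial condition at time $t_0=\ep^2$. We always assume that $\ep$ is small.

Let $\pi_a$ be the nearest point projection of $W$ onto the ball of radius $a$. For $0<\delta\le1$ and a $W$ valued field $u$, with layers $u_j$ at scale $\sqrt t$, define
\[
\Theta_tu=\sum_j\pi_{\delta2^{-j\kappa}}(u_j),\qquad q_t(u)=Q(\Theta_tu).
\]
The map $q_t$ preserves symmetry and is piecewise constant in $t$. The number $\delta$ will be subject to finitely many conditions of the form $c\delta\le1$, with $c$ independent of $\delta$. We fix it so that all of them hold. In particular $\delta$ does not depend on $K$.

\begin{lemma}\label{lemq}
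With $\ell=\sqrt t$ and constants independent of $\delta$,
\begin{align}
\|q_t(u)\|_{\ell,p}&\le c\min(\delta,\|u\|_{\ell,2p})^2,\label{q1}\\
\|q_t(u)-q_t(\tilde u)\|_{\ell,p}&\le c\delta\|u-\tilde u\|_{\ell,p},\label{q2}\\
\|q_t(u)-Q(u)\|_{\ell,2}&\le c\delta^{-2}\|u\|_{\ell,18}^4(1+\|u\|_{\ell,18}).\label{q3}
\end{align}
\end{lemma}

\begin{proof}
The map $\pi_a$ is 1-Lipschitz, is bounded by $a$, and satisfies $|\pi_ay-y|\le|y|^3/a^2$. Lemma \ref{lemnorm} b) therefore gives $\|\Theta_tu\|_{\ell,\infty}\le c\delta$ and
\[
\|\Theta_tu-\Theta_t\tilde u\|_{\ell,p}\le c\|u-\tilde u\|_{\ell,p},\qquad
\|\Theta_tu-u\|_{\ell,6}\le c\delta^{-2}\|u\|_{\ell,18}^3 .
\]
Now expand $Q$ and use Lemma \ref{lemnorm} c).
\end{proof}

\begin{lemma}\label{lemgron}
Let $|\cdot|_t$ denote one of the norms $\|\cdot\|_p$, $\|\cdot\|_{\sqrt t,p}$ or, for a fixed sample, $\|\cdot\|_{L^\infty(M)}$. Then
\begin{equation}\label{heat}
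|J_te^{(t-s)\Delta}F|_t\le c\sqrt t\,(1-s/t)^{-1/2}|F|_s,\qquad0<s<t\le1 .
\end{equation}
Let $D$ be a mild solution to $\p_tD=\Delta D+t^{-3/2}F$ over $[s,1]$ for which $y(t):=|J_tD(t)|_t$ is bounded. If $|F(t)|_t\le c\delta y(t)+at^\alpha$, with $\alpha\ge1$, then
\begin{equation}\label{gron}
y(t)\le c(t/s)^\alpha y(s)+cat^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{heat} follows from the form of the heat kernel and Lemma \ref{lemnorm} d). Duhamel's formula then gives
\[
y(t)\le c\frac ts\,y(s)+c\int_s^t(t/\tau)^{1/2}(1-\tau/t)^{-1/2}\big(\delta y(\tau)+a\tau^\alpha\big)\frac{d\tau}\tau .
\]
Since $\int_0^1x^{\alpha-3/2}(1-x)^{-1/2}dx\le\pi$, the supremum $y^*$ of $t^{-\alpha}y(t)$ satisfies $y^*\le cs^{-\alpha}y(s)+c\delta y^*+ca$. Take $c\delta\le1/2$.
\end{proof}

For a coupling $\lambda\ge0$ the \emph{truncated equation} is
\begin{equation}\label{trunc}
U(t)=\lambda e^{(t-t_0)\Delta}\rho_\ep*X+\int_{t_0}^ts^{-3/2}e^{(t-s)\Delta}q_s(u(s))\,ds,\qquad u(t):=J_tU(t).
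\end{equation}
By \eqref{q2} and \eqref{heat}, Picard iteration produces a unique solution over $[t_0,1]$ for which $u$ is continuous into $L^p(\PP)$ for every $p<\infty$. It is symmetric, and it depends continuously on $\lambda$, uniformly in $t$.

\subsection{Apriori estimates}

Define $N_sF=F-e^sz(F)X_s$, so that $z(N_sF)=0$. The \emph{running coupling} is $Z(t)=e^tz(U(t))$. It is piecewise $C^1$ and satisfies
\begin{equation}\label{Zeq}
Z(t_0)=\lambda e^{t_0}\hat\rho(\ep e_1)=\lambda(1+O(\ep^2)),\qquad tZ'(t)=e^tt^{-1/2}z\big(q_t(u(t))\big).
\end{equation}
With $\Kc(t,s)=s^{-1/2}J_te^{(t-s)\Delta}N_s$, equation \eqref{trunc} says that $u=v+w$, where
\begin{equation}\label{vw}
v(t)=Z(t)J_tX_t+v_0(t),\qquad w(t)=\int_{t_0}^t\Kc(t,s)q_s(u(s))\frac{ds}s,
\end{equation}
and $v_0(t)=J_te^{(t-t_0)\Delta}N_{t_0}U(t_0)$. The field $v$ lies in the first chaos. Put
\[
\bar Z(t)=\max_{t_0\le s\le t}|Z(s)|,\qquad\sigma(t)=m(\sqrt t)\bar Z(t).
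\]
Both functions are nondecreasing, and $\sigma\le\bar Z$.

\begin{theorem}\label{thmap}
There is a number $z_*\in(0,1]$, depending on $K$ and $\gamma$, such that if $\bar Z(t)\le z_*$ then, for $2\le p<\infty$,
\begin{align}
\|v(t)\|_{\sqrt t,p}&\le c\sigma(t)\sqrt{p+n},&\|v_0(t)\|_{\sqrt t,p}&\le c\sigma(t)\frac{t_0}t\sqrt{p+n},\label{apv}\\
\|w(t)\|_{\sqrt t,p}&\le\sigma(t)^2(cp+c_*),&\|q_t(u(t))\|_{\sqrt t,p}&\le c\sigma(t)^2(p+n).\label{apw}
\end{align}
\end{theorem}

The averaging theorem enters the proof in the following form.

\begin{lemma}\label{lemK}
For a symmetric $V$ valued field $F$ and $0<s<t\le1$,
\begin{equation}\label{K2}
\|\Kc(t,s)F\|_{\sqrt t,2}\le c(s/t)^{1/4}(1-s/t)^{-1/2}\|F\|_{\sqrt s,2}.
\end{equation}
If $\|F\|_{\sqrt s,p}\le p+n$ for all $p\in[2,\infty)$, then
\begin{equation}\label{Kp}
\|\Kc(t,s)F\|_{\sqrt t,p}\le(s/t)^{1/32}(1-s/t)^{-1/2}(cp+c_*).
\end{equation}
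\end{lemma}

\begin{proof}
Let $G=N_sF$. By \eqref{z1} and Lemma \ref{lemnorm} e),
\[
\|G\|_{\sqrt s,p}\le\|F\|_{\sqrt s,p}+c\sqrt{(p+n)/n}\,\|F\|_{\sqrt s,2}.
\]
This is at most $c\|F\|_{\sqrt s,2}$ if $p=2$, and at most $c(p+n)$ under the hypothesis of \eqref{Kp}. For $s\ge t/2$ the lemma now follows from \eqref{heat}. For $s\le t/2$ each component of $J_te^{(t-s)\Delta}$ is $\sqrt t$ times convolution with $\varphi_{\sqrt t}$, for a test function $\varphi$. So the components of $\Kc(t,s)F$ have the form $L\,\varphi_{L\ell}*G$, with $\ell=\sqrt s$ and $L=\sqrt{t/s}$, and Theorem \ref{thmavg} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmap}]
We may assume that $\lambda>0$. The field $e^{(t-t_0)\Delta}N_{t_0}U(t_0)$ is obtained from $X$ by the multiplier
\[
\lambda\big(\hat\rho(\ep k)-e^{t_0}\hat\rho(\ep e_1)e^{-t_0|k|^2}\big)e^{-(t-t_0)|k|^2}.
\]
Since $\hat\rho$ is even and $\hat\rho(0)=1$, this equals $\lambda(t_0/t)\hat\varphi(\sqrt t\,k)$ for a test function $\varphi$. As $\lambda\le2\bar Z$, Lemma \ref{lemnorm} e) gives \eqref{apv}.

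Let $c_1,c_2\ge1$ be constants to be chosen. Suppose that $8c_1\delta\le1$, that $8c_2z_*\le1$, and that
\begin{equation}\label{boot}
\|w(s)\|_{\sqrt s,p}\le2\sigma(s)^2(c_1p+c_2)\qquad\text{for all }p\ge2\text{ and }s\le t .
\end{equation}
Write $\sigma=\sigma(s)$ and $y=\|w(s)\|_{\sqrt s,2p}\le4\sigma^2(c_1p+c_2)$. By \eqref{q1} and \eqref{apv},
\[
\|q_s(u(s))\|_{\sqrt s,p}\le c\sigma^2(p+n)+c\min(\delta y,y^2).
\]
If $c_1p\ge c_2$ then $\delta y\le\sigma^2p$. Otherwise $y^2\le64c_2^2\sigma^4\le\sigma^2$. Thus
\[
\|q_s(u(s))\|_{\sqrt s,p}\le c\sigma(s)^2(p+n),
\]
with $c$ independent of $c_1,c_2$ and $\delta$. Insert this into \eqref{Kp} and integrate to find $\|w(t)\|_{\sqrt t,p}\le\sigma(t)^2(cp+c_*)$, again with constants independent of $c_1,c_2$ and $\delta$. Take these two constants as $c_1$ and $c_2$. Then \eqref{boot} implies the same inequality without the factor two, and the condition on $\delta$ does not involve $K$.

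It remains to observe that $w(t_0)=0$ and that $\sup_p\|w(t)\|_{\sqrt t,p}/(c_1p+c_2)$ is continuous in $t$. Indeed $w$ is continuous in each $L^p$. Moreover, for fixed $\ep$ and $\lambda$ it is the sum of a bounded field and a Gaussian one, so that $\|w(t)\|_p=O(\sqrt p)$ uniformly in $t$. Hence \eqref{boot} persists as long as $\bar Z\le z_*$.
\end{proof}

\section{The running coupling}\label{secrun}

\subsection{The differential equation for $Z$}

\begin{theorem}\label{thmloop}
Let $\beta=(1-2\gamma)b/4$. There is a bounded function $\eta$ on $(0,1]$, independent of $\ep$ and $\lambda$, with $\eta(t)\to0$ as $t\downarrow0$, such that if $\bar Z(t)\le z_*$ then
\begin{equation}\label{loop}
\big|tZ'-\beta m(\sqrt t)^2Z^3\big|\le c_*m(\sqrt t)^2\bar Z^3\big(\sigma+(t_0/t)^{1/4}+\eta(t)\big).
\end{equation}
\end{theorem}

\begin{proof}
Write $m=m(\sqrt t)$, and write $F=O(a)$ for $\|F\|_{\sqrt t,2}\le c_*a$. By Theorem \ref{thmap}, \eqref{q3} and Lemma \ref{lemnorm} c),
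\begin{equation}\label{expand}
q_t(u)=Q_2(v,v)+2Q_2(v,w)+Q_3(v,v,v)+O(\sigma^4).
\end{equation}
The first term has mean zero, and so lies in the second chaos. The others are $O(\sigma^3)$. Hence \eqref{Zeq} and \eqref{z1} give $|tZ'|\le c_*\bar Z\sigma^2$, so that
\[
|Z(t)-Z(s)|\le c_*\bar Z(t)\sigma(t)^2\log(t/s),\qquad s\le t .
\]
Combining this with \eqref{apv} and with \eqref{expand} at time $s$, we find
\[
\big\|\Pi_2q_s(u(s))-Z(t)^2Q_2(J_sX_s,J_sX_s)\big\|_{\sqrt s,2}\le c_*\sigma(t)^2\Big(\sigma(t)\log\frac{et}s+\frac{t_0}s\Big).
\]
Since $\Pi_2N_s=N_s\Pi_2=\Pi_2$, it follows from \eqref{K2} that
\[
\Pi_2w(t)=Z(t)^2J_tY+O\big(\sigma^3+\sigma^2(t_0/t)^{1/4}\big),
\]
where $Y=\int_{t_0}^ts^{-3/2}e^{(t-s)\Delta}Q_2(J_sX_s,J_sX_s)ds$ and $J_tY=O(m^2)$.

Now $v$ lies in the first chaos and $w$ is centered, so $\Pi_1Q_2(v,w)=\Pi_1Q_2(v,\Pi_2w)$. On the second chaos $\|\cdot\|_{\ell,4}\le3\|\cdot\|_{\ell,2}$ by hypercontractivity. Therefore \eqref{expand} gives
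\[
\Pi_1q_t(u)=Z^3t^{3/2}\,\Pi_1\Xi+O\big(\sigma^4+\sigma^3(t_0/t)^{1/4}\big),
\]
where, with $X$ standing for $X_t$,
\begin{equation}\label{Xi}
\Xi_i=[X_j,2\p_jY_i-\p_iY_j]+[Y_j,2\p_jX_i-\p_iX_j]+[X_j,[X_j,X_i]].
\end{equation}
By \eqref{Zeq} and \eqref{z1} it suffices to show that $|tm^{-2}z(\Xi)-\beta|\le c_*(t_0/t+\eta(t))$.

Let $\ab=e_2\otimes\tb_1\in V$. By Gaussian integration by parts, $z(\Xi)\ab$ is the expected derivative of $\Xi(0)$ when the underlying Gaussian field is varied in the direction $\ab\cos x_1$. This expectation is a sum over $k$, and over $k'=\pm e_1$, of entries of $S(k)$ multiplied by factors of the two forms
\[
e^{-2t|k|^2-t|k'|^2}\qquad\text{and}\qquad P(k,k')\int_{t_0}^te^{-(t+s)|k|^2-(t-s)|k+k'|^2-s|k'|^2}ds,
\]
with $P$ a homogeneous quadratic polynomial. Setting $k'=0$ changes each factor by at most $c_*\sqrt t\,e^{-t|k|^2/2}$. By \eqref{var} it changes $tm^{-2}z(\Xi)$ by at most $c_*\sqrt t$. We may therefore vary in the constant direction $\ab$. The variation of $Y_i$ is then
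\[
(t-t_0)[\ab_l,\,2\p_lX_i-\p_iX_l].
\]
Put $\varsigma(k)=(2\pi)^{-d}e^{-2t|k|^2}|k|^{2-d}m(1/|k|)^2$. The matrix in parentheses in \eqref{cov} has trace $d-1+\xi$ and multiplies $k$ by $\xi$. By \eqref{cas},
\[
\sum_a[\tb_a,[\ab_l,\tb_a]]=h\ab_l=-\sum_a[[\ab_l,\tb_a],\tb_a].
\]
The expected variations of the three terms in \eqref{Xi} are therefore, in order,
\begin{align*}
&h(t-t_0)\sum_k\varsigma(k)\,(2d-2-\xi)\,k_ik_l\,\ab_l,\\
&h(t-t_0)\sum_k\varsigma(k)\big((2d-4-\xi)k_ik_l+2|k|^2\delta_{il}\big)\ab_l,\\
&h\sum_k\varsigma(k)\big((2-d-\xi)\delta_{il}-(1-\xi)k_ik_l/|k|^2\big)\ab_l .
\end{align*}
By the symmetry of the lattice, $k_ik_l$ may be replaced by $\delta_{il}|k|^2/d$. The total is $\ab_i$ times
\[
\frac hd\Big((6d-6-2\xi)(t-t_0)\sum_k|k|^2\varsigma(k)-(d-1)(d-1+\xi)\sum_k\varsigma(k)\Big).
\]
These are Riemann sums in the variable $\sqrt t\,k$. Since $m$ varies slowly, \eqref{slow} and dominated convergence give, as $t\downarrow0$,
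\begin{equation}\label{riem}
\frac t{m^2}\sum_k\varsigma(k)\to\omega_d\int_0^\infty e^{-2r^2}r\,dr=\frac{\omega_d}4,\qquad
\frac{t^2}{m^2}\sum_k|k|^2\varsigma(k)\to\frac{\omega_d}8 .
\end{equation}
Finally,
\[
\frac{h\omega_d}{4d}\big(3d-3-\xi-(d-1)(d-1+\xi)\big)=\frac{h\omega_d}{4d}\big((d-1)(4-d)-d\xi\big)=\beta,
\]
which completes the proof.
\end{proof}

\subsection{Choice of the bare coupling}

Suppose that $\lambda>0$. As long as $\bar Z\le z_*$ and $Z/\bar Z$ is bounded below by a positive constant, \eqref{loop} may be written
\begin{equation}\label{loop2}
\big|t(Z^{-2})'+2\beta m(\sqrt t)^2\big|\le c_*m(\sqrt t)^2\big(\sigma+(t_0/t)^{1/4}+\eta(t)\big),
\end{equation}
with $c_*$ depending also on that constant. We note also that
\begin{equation}\label{intm}
\Big|\int_t^1m(\sqrt s)^2\frac{ds}s-\frac{2\Lambda(\sqrt t)}{1-2\gamma}\Big|\le c_* .
\end{equation}

\begin{corollary}\label{corcrit}
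Let $b>0$. After decreasing $z_*$, the following holds. If $\lambda>0$ and $\bar Z(1)\le z_*$, then $Z\ge\bar Z/2$ on $[t_0,1]$ and
\begin{equation}\label{Zasym}
Z(t)^{-2}=Z(1)^{-2}+(b+o(1))\Lambda(\sqrt t)\qquad\text{as }t\downarrow0,
\end{equation}
uniformly in $\lambda$, $\rho$ and $\ep\le\sqrt t$. In particular there is a $t_1>0$, independent of these parameters, such that $\sigma(t)^2\log(1/t)\le10/b$ for $t_0\le t\le t_1$.
\end{corollary}

\begin{proof}
Consider the maximal interval starting at $t_0$ on which $Z\ge\bar Z/2$. Choose $z_*$ so small that $c_*\sigma\le\beta$ in \eqref{loop2}. Then $t(Z^{-2})'$ is bounded by $c_*$, and it is negative outside a set whose measure with respect to $dt/t$ is at most $c_*$. Hence $Z^{-2}\le\bar Z^{-2}+c_*\le2\bar Z^{-2}$ if $z_*$ is small. By continuity the interval is all of $[t_0,1]$.

Integrating \eqref{loop2} from $t$ to $1$ and using \eqref{intm} gives $Z(t)^{-2}\ge(b/2+o(1))\Lambda(\sqrt t)$. So $\sigma(t)\to0$ uniformly, and a second integration gives \eqref{Zasym}. The last assertion follows because $\sigma^2\log(1/t)\le8Z^2\Lambda(\sqrt t)$.
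\end{proof}

\begin{definition}\label{defbare}{\rm (Renormalization condition)
Let $b>0$ and $\theta_*=z_*/2$. For $0<\theta\le\theta_*$, let $\lambda_\ep(\theta)$ be the smallest $\lambda\ge0$ for which $Z(1)=\theta$.
}\end{definition}

Such a $\lambda$ exists. Indeed $Z(1)$ and $\bar Z(1)$ are continuous in $\lambda$ and vanish at $\lambda=0$. Since $\bar Z(1)\ge\lambda/2$, there is a first $\lambda$ at which $\bar Z(1)=z_*$, and there $Z(1)\ge\theta_*$ by Corollary \ref{corcrit}. The same argument shows that
\begin{equation}\label{range}
\bar Z(1)\le z_*\quad\text{and}\quad0\le Z(1)\le\theta_*\qquad\text{for }0\le\lambda\le\lambda_\ep(\theta_*).
\end{equation}
Putting $t=t_0$ in \eqref{Zasym} gives $b\lambda_\ep(\theta)^2\Lambda(\ep)\to1$.

\begin{corollary}\label{corweak}
Let $b$ have either sign. Suppose that $\lambda_\ep^2\Lambda(\ep)\to\mu>0$ with $b\mu<1$. Then, as $\ep\downarrow0$, uniformly for $t_0\le t\le1$,
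\begin{equation}\label{weakZ}
Z(t)/\lambda_\ep=\big(1-b\mu(1-x)\big)^{-1/2}+o(1),\qquad x:=\Lambda(\sqrt t)/\Lambda(\ep).
\end{equation}
Moreover $\sigma(t)^2\log(1/t)\le3\mu$ on $[t_0,1]$ for small $\ep$.
\end{corollary}

\begin{proof}
Choose $a>1$ so that the main term in \eqref{weakZ} lies in $(1/a,a)$ for all $x\in[0,1]$. As long as $Z/\lambda_\ep\in[1/a,a]$, the inequality \eqref{loop2} holds, with $\sigma\le a\lambda_\ep\to0$. Integrate it from $t_0$ to $t$ and multiply by $\lambda_\ep^2$. By \eqref{intm} this gives \eqref{weakZ}, which in turn shows that $Z/\lambda_\ep$ cannot leave $[1/a,a]$. The last assertion follows from $\sigma^2\log(1/t)\le2\bar Z^2x\Lambda(\ep)$ and $x\le\min(1,\,1-b\mu(1-x))$.
\end{proof}

\subsection{Dependence on the cutoff}

\begin{proposition}\label{propcomp}
Let $U$ and $\tilde U$ be solutions to \eqref{trunc} with cutoffs $\tilde\ep\le\ep$, and with any mollifiers and couplings. Suppose that both running couplings are bounded by $z_*$ in absolute value. Then
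\[
\|u(t)-\tilde u(t)\|_{\sqrt t,2}\le c_*t^{-1/8}\big(\ep^{1/4}+|Z(1)-\tilde Z(1)|\big),\qquad\ep^2\le t\le1 .
\]
\end{proposition}

\begin{proof}
Denote the left side by $y(t)$. By \eqref{vw},
\begin{align*}
u-\tilde u={}&(Z-\tilde Z)J_tX_t+\Big\{v_0-\tilde v_0-\int_{\tilde t_0}^{t_0}\Kc(t,s)q_s(\tilde u)\frac{ds}s\Big\}\\
&+\int_{t_0}^t\Kc(t,s)\big(q_s(u)-q_s(\tilde u)\big)\frac{ds}s .
\end{align*}
The expression in braces has norm at most $c_*(t_0/t)^{1/4}$, by Theorem \ref{thmap} and \eqref{K2}. For the first term, integrate \eqref{Zeq} backward from time one. By \eqref{z1} and \eqref{q2},
\[
|Z(t)-\tilde Z(t)|\le|Z(1)-\tilde Z(1)|+\frac{c\delta}{m(\sqrt t)\sqrt n}\int_t^1y(s)\frac{ds}s,
\]
while $\|J_tX_t\|_{\sqrt t,2}\le c\,m(\sqrt t)\sqrt n$. The factors $\sqrt n$ cancel, and we obtain
\begin{align*}
y(t)\le{}&c_*(t_0/t)^{1/4}+c_*|Z(1)-\tilde Z(1)|\\
&+c\delta\int_t^1y(s)\frac{ds}s+c\delta\int_{t_0}^t(s/t)^{1/4}(1-s/t)^{-1/2}y(s)\frac{ds}s .
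\end{align*}
If $y(s)$ is replaced by $s^{-1/8}$, both integrals are at most $ct^{-1/8}$. Multiply by $t^{1/8}$, take the supremum over $[t_0,1]$, and absorb the last two terms into the left side.
\end{proof}

\section{Removal of the truncation}\label{secremove}

\subsection{Large fields}

The truncation $\Theta_t$ involves conditional expectations, so \eqref{trunc} is not an equation for individual samples. Let $\hat C$ be the solution to the pathwise equation
\begin{equation}\label{hat}
\p_t\hat C=\Delta\hat C+t^{-3/2}Q(\pi_\delta\hat u),\qquad\hat u:=J_t\hat C,\qquad\hat C(t_0)=\lambda\rho_\ep*X .
\end{equation}
The function $Q\circ\pi_\delta$ is bounded by $c\delta^2$ and has Lipschitz constant at most $c\delta$. So \eqref{hat} has a unique mild solution which is continuous from $[t_0,1]$ into $C^1(M)$. By \eqref{aug2},
\begin{equation}\label{agree}
C_\ep(t-\ep^2)=\hat C(t)\quad\text{as long as}\quad\sup_{t_0\le s\le t}\|\hat u(s)\|_{L^\infty(M)}\le\delta .
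\end{equation}

\begin{theorem}\label{thmlarge}
There is a constant $\mu_0\in(0,1]$, depending only on $d,\xi$ and $\Rc$, with the following property. Suppose that $\bar Z(1)\le z_*$ and that
\begin{equation}\label{SF}
\sigma(t)^2\log(1/t)\le10\mu_0\qquad\text{for }t_0\le t\le t_1 .
\end{equation}
Then, with constants $c_*$ that may depend also on $t_1$,
\begin{align}
&\|\hat u(t)-u(t)\|_2\le c_*\sigma(1)^2t^\kappa,&&t_0\le t\le1,\label{close}\\
&\PP\Big(\sup_{t_0\le t\le\tau}\|\hat u(t)\|_{L^\infty(M)}>\delta/2\Big)\le c_*\tau,&&t_0\le\tau\le1 .\label{large}
\end{align}
\end{theorem}

\begin{proof}
Put $p(t)=5\kappa\log(1/t)$. Choose $t_2\le t_1$ so that $p(t_2)$ exceeds $n$, $2d$ and the constant $c_*$ in \eqref{apw}. By Theorem \ref{thmap} and \eqref{SF},
\begin{equation}\label{small}
\|u(t)\|_{\sqrt t,p(t)}\le c\sqrt{\mu_0}\qquad\text{for }t_0\le t\le t_2 .
\end{equation}
Neither this constant nor $\delta$ depends on $K$. We may therefore choose $\mu_0$, independently of $K$, so that each of the factors $c\sqrt{\mu_0}/\delta$ below is at most $e^{-1}$.

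Let $f(t)=Q(\pi_\delta u(t))-q_t(u(t))$. At a given point $f$ vanishes unless $|u|>\delta$, or $|u_j|>\delta2^{-j\kappa}$ for some layer. For $t\le t_2$, Lemma \ref{lemnorm} b), \eqref{small} and Markov's inequality show that each of these events has probability at most $(c\sqrt{\mu_0}/\delta)^{p(t)}\le t^{5\kappa}$. There are at most $c\log(e/t)$ of them. Hence $\PP(f\ne0)\le c_*t^{4\kappa}$ for all $t\in[t_0,1]$. Since $\|f\|_4\le c_*\sigma^2$, H\"older's inequality gives $\|f(t)\|_2\le c_*\sigma(1)^2t^\kappa$. Now \eqref{close} follows from \eqref{gron}, applied to $D=\hat C-U$ with $\alpha=\kappa$ and $s=t_0$.

For \eqref{large} we may assume that $\tau\le t_2/2$. Let $t_0\le s\le\tau/2$ and $p=p(s)$. For $2s\le t\le4s$, Duhamel's formula from time $s$ and \eqref{heat} give
\[
\|\hat u(t)\|_{L^\infty(M)}\le c\delta^2+cs^{-d/(2p)}\|u(s)\|_{L^p(M)}+cs^{-d/4}\|\hat u(s)-u(s)\|_{L^2(M)}.
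\]
The first term is at most $\delta/4$ by the choice of $\delta$. Since $s^{-d/(2p)}\le e$, the second exceeds $\delta/8$ with probability at most $|M|(c\sqrt{\mu_0}/\delta)^p\le cs$. By \eqref{close} the third exceeds $\delta/8$ with probability at most $c_*s^{2\kappa-d/2}\le c_*s$.

For $t_0\le t\le2t_0$ we have instead, by Sobolev's inequality on balls of radius $\ep$ and with $p=p(t_0)$,
\[
\|\hat u(t)\|_{L^\infty(M)}\le c\delta^2+c\ep^{-d/p}\big\||u(t_0)|+\ep|\nabla u(t_0)|\big\|_{L^p(M)}.
\]
By Lemma \ref{lemnorm} e) and \eqref{SF} the last term exceeds $\delta/4$ with probability at most $|M|(c\sqrt{\mu_0}/\delta)^p\le ct_0$. Adding these probabilities over $s=2^jt_0\le\tau/2$ proves \eqref{large}.
\end{proof}

\subsection{Proofs of Theorems \ref{thmaug} and \ref{thmweak}}

\begin{proof}[Proof of Theorem \ref{thmaug}]
Define $\theta_*$ and $\lambda_\ep(\theta)$ by Definition \ref{defbare}. Consider any sequence $\ep\downarrow0$, with mollifiers in $\Rc$ and couplings in $[0,\lambda_\ep(\theta_*)]$, along which $Z_\ep(1)$ converges to some $\theta\in[0,\theta_*]$. Since $b\ge1/\mu_0$, the hypotheses of Theorem \ref{thmlarge} hold uniformly, by \eqref{range} and Corollary \ref{corcrit}.

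{\it Convergence.} By Proposition \ref{propcomp}, $u_\ep(t)$ and $Z_\ep(t)$ converge to limits $u^\theta(t)=J_tU^\theta(t)$ and $Z^\theta(t)$ which depend only on $\theta$. For $0<s\le t$, \eqref{gron} with $\alpha=1$ and \eqref{close} then give
\[
\limsup_{\ep,\tilde\ep\downarrow0}\|\hat u_\ep(t)-\hat u_{\tilde\ep}(t)\|_2\le\frac cs\limsup_{\ep,\tilde\ep\downarrow0}\|\hat u_\ep(s)-\hat u_{\tilde\ep}(s)\|_2\le c_*s^{\kappa-1}.
\]
Let $s\downarrow0$. We see that $\hat u_\ep(t)$ converges in $L^2$ to a field $\hat u^\theta(t)=J_t\hat C^\theta(t)$, which again depends only on $\theta$. The choice $\lambda_\ep=0$ shows that $\hat C^0=0$.

The nonlinear term in \eqref{hat} is bounded. So Duhamel's formula from time $s/2$ bounds the H\"older norm of order $1/2$ of $\hat u_\ep(s)$ by an $s$ dependent constant times $1+\|\hat u_\ep(s/2)\|_{L^2(M)}$. By interpolation $\hat u_\ep(s)$ converges uniformly on $M$, in probability. Then \eqref{gron} in the supremum norm shows that
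\begin{equation}\label{unif}
\sup_{[s,1]\times M}|\hat u_\ep-\hat u^\theta|\to0\quad\text{in probability, for each }s>0 .
\end{equation}
In particular $\hat C^\theta$ solves the differential equation in \eqref{hat} over $(0,1]$.

Let $2T$ be the supremum of the times $t\in[0,1]$ for which $|\hat u^\theta|\le\delta/2$ on $(0,t]\times M$. By \eqref{large} and \eqref{unif}, $\PP(T<\tau)\le c_*\tau$. The same two facts show that
\[
\limsup_{\ep\downarrow0}\PP\Big(\sup_{[\ep^2,2T]\times M}|\hat u_\ep|>\delta\Big)\le c_*s\qquad\text{for every }s>0 .
\]
So with probability tending to one $\hat C_\ep$ solves \eqref{aug} over $[\ep^2,2T]$, and so does $C^\theta:=\hat C^\theta$ over $(0,2T]$. On this event interior parabolic estimates bound all derivatives on compact time intervals, and \eqref{unif} improves to convergence in $C^\infty$. In view of \eqref{agree} this proves a). By \eqref{range} it proves the second assertion of c) as well.

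{\it Initial behavior.} Let $\theta>0$. Passing to the limit in Theorem \ref{thmap}, \eqref{close} and \eqref{Zasym}, we obtain
\begin{gather}
\|u^\theta-Z^\theta J_tX_t\|_{\sqrt t,2}\le c_*m(\sqrt t)^2(Z^\theta)^2,\qquad\|\hat u^\theta-u^\theta\|_2\le c_*t^\kappa,\label{lim1}\\
b\Lambda(\sqrt t)Z^\theta(t)^2\to1\qquad\text{as }t\downarrow0 .\label{lim2}
\end{gather}
The field $G=\sqrt t\,(U^\theta(t)-Z^\theta(t)X_t)$ has $z(G)=0$ and $\|G\|_{\sqrt t,2}\le c_*$. Apply \eqref{avg2} with $L=t^{-1/2}$. It shows that the pairing of $U^\theta(t)-Z^\theta(t)X_t$ with a fixed smooth form is $O(t^{1/4})$ in $L^2(\PP)$. By \eqref{lim1} the same is true with $\hat C^\theta$ in place of $U^\theta$. Together with \eqref{lim2} this proves b).

{\it Distinctness.} Suppose that, almost surely, $C^\theta$ and $C^{\tilde\theta}$ agree on some interval $(0,\tau)$. Pathwise uniqueness for \eqref{hat} gives $\hat u^\theta=\hat u^{\tilde\theta}$ on $(0,1]$. By \eqref{lim1} and Lemma \ref{lemnorm} a), $\|u^\theta(s)-u^{\tilde\theta}(s)\|_{\sqrt s,2}\le c_*s^{\kappa/2}$. Then \eqref{q2} and \eqref{gron} give $\|u^\theta(1)-u^{\tilde\theta}(1)\|_2\le c_*s^{\kappa/2-1}$ for every $s>0$. Hence $\theta=Z^\theta(1)=Z^{\tilde\theta}(1)=\tilde\theta$.
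\end{proof}

\begin{proof}[Proof of Theorem \ref{thmweak}]
By Corollary \ref{corweak}, $\bar Z(1)=O(\lambda_\ep)$, and Theorem \ref{thmlarge} applies for small $\ep$. Theorem \ref{thmap} and \eqref{close} give
\[
\|\hat u_\ep(t)-Z(t)J_tX_t\|_2=o(\lambda_\ep),
\]
and \eqref{weakZ} gives $Z(t)/\lambda_\ep\to(1-b\mu)^{-1/2}$, both locally uniformly in $t\in(0,1]$. In particular $\hat u_\ep(t)\to0$. As in the proof of \eqref{unif}, this convergence is uniform on $[s,1]\times M$ in probability. By \eqref{large}, $|\hat u_\ep|\le\delta$ on $[t_0,1]\times M$ with probability tending to one. The theorem now follows from \eqref{agree}.
\end{proof}

\section{Recovery of $A$ from $C$}

We now prove Theorem \ref{thmmain}. Let $d=3$ and $\xi=0$. Then $\omega_3=1/(2\pi^2)$ and
\[
b=\frac h{3\pi^2(1-2\gamma)}.
\]
Put $h_0=3\pi^2/\mu_0$. Condition \eqref{hcond} says that $b\ge1/\mu_0$, so Theorem \ref{thmaug} applies and \eqref{bare} holds.

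\subsection{Construction of $A$}

If $C$ is a smooth solution to \eqref{aug} and $k(t,x)\in K$ is a smooth solution to
\begin{equation}\label{ode}
(\p_tk)k^{-1}=d^*C,
\end{equation}
then $C(t)^{k(t)}$ solves \eqref{ymh}. This is the ZDS procedure, and it follows from the identity $\p_t(C^k)=k^{-1}\big(\p_tC+d_C((\p_tk)k^{-1})\big)k$. As in \cite{G}, we normalize $k$ at a positive time.

On the event that $C_\ep$ exists over $[0,T]$, let $k_\ep$ solve \eqref{ode} for $C_\ep$ with $k_\ep(T)=I$, and put $g_\ep=k_\ep(0)$. Off this event put $g_\ep=I$. By uniqueness of smooth solutions to \eqref{ymh}, on this event
\[
A_\ep(t)^{g_\ep}=C_\ep(t)^{k_\ep(t)},\qquad0\le t\le T .
\]
Let $k$ solve \eqref{ode} for $C^\theta$ over $(0,T]$ with $k(T)=I$. Define $A^\theta(t)=C^\theta(t)^{k(t)}$, and extend this solution to $(0,\infty)$ by R\aa de's theorem.

To prove convergence in probability we may pass to a subsequence along which the convergence in Theorem \ref{thmaug} a) is almost sure. Then $k_\ep\to k$, and therefore $A_\ep^{g_\ep}\to A^\theta$, in $C^\infty((0,T]\times M)$.

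For $T<T'<\infty$ the set $\{A^\theta(t):T\le t\le T'\}$ is compact in $C^\infty(M)$. For initial values in a neighborhood of this set, the strictly parabolic equation \eqref{aug} has solutions over a common time interval, and they depend continuously on the initial value in $C^\infty$. By \eqref{ode} the same is true of \eqref{ymh}. Finitely many such steps extend the convergence to $[T,T']$. This proves 1). Wilson loop variables are gauge invariant and are continuous under uniform convergence, so 2) follows.

\subsection{Initial behavior of $A$}

For $t\le T$ the curvatures of $A^\theta(t)$ and $C^\theta(t)$ have the same pointwise norm. Write $Z=Z^\theta(t)$, $m=m(\sqrt t)$ and $B_C$ for the curvature of $C^\theta(t)$. On the event $\{T\ge t\}$ we have $|\hat u^\theta(t)|\le1$, and therefore
\[
|tB_C-Z\,t\,dX_t|\le c|\hat u^\theta-ZJ_tX_t|+c|ZJ_tX_t|^2 .
\]
By \eqref{lim1} and \eqref{lim2} the right side has norm $O(m^2Z^2)=o(mZ)$ in $L^2(\PP)$. It remains to find the energy of the linear term. By \eqref{riem},
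\[
\E|dX_t|^2=2n\sum_k|k|^2\varsigma(k)\sim\frac{nm^2}{8\pi^2t^2}.
\]
By Parseval's identity the spatial mean of $|dX_t|^2$ is a sum of independent terms, one for each pair $\pm k$. Its variance is at most $c_*\sum_k|k|^4\varsigma(k)^2\le c_*m^4t^{-5/2}$, which is negligible in comparison with the square of its expectation. Hence, in probability,
\[
\frac{t^2}{m^2Z^2}\,\frac1{|M|}\int_M|B^\theta(t)|^2dx\to\frac n{8\pi^2}.
\]
By \eqref{lim2}, $m^2Z^2\log(1/t)\to2/b$. The limit in \eqref{energy} is therefore $n/(4\pi^2b)=3(1-2\gamma)n/(4h)$. This proves 3), and with it Theorem \ref{thmmain}.

\begin{thebibliography}{99}

\bibitem{Ba} F. Barthe, \emph{On a reverse form of the Brascamp-Lieb inequality}, Invent. Math. 134 (1998), 335--361.

\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The Brascamp-Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. 17 (2008), 1343--1415.

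\bibitem{BM} P. Breuer and P. Major, \emph{Central limit theorems for non-linear functionals of Gaussian fields}, J. Multivariate Anal. 13 (1983), 425--441.

\bibitem{BKL} J. Bricmont, A. Kupiainen and G. Lin, \emph{Renormalization group and asymptotics of solutions of nonlinear parabolic equations}, Comm. Pure Appl. Math. 47 (1994), 893--922.

\bibitem{CC1} S. Cao and S. Chatterjee, \emph{The Yang-Mills heat flow with random distributional initial data}, Comm. Partial Differential Equations 48 (2023), 209--251.

\bibitem{CC2} S. Cao and S. Chatterjee, \emph{A state space for 3D Euclidean Yang-Mills theories}, Comm. Math. Phys. 405 (2024).

\bibitem{CSZ} F. Caravenna, R. Sun and N. Zygouras, \emph{The critical 2d stochastic heat flow}, Invent. Math. 233 (2023), 325--460.

\bibitem{CD} B. Castillo and A. Dunlap, \emph{McKean-Vlasov limits of scaling-critical reaction-diffusion equations with random initial data}, arXiv:2509.06260.

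\bibitem{CCHS} A. Chandra, I. Chevyrev, M. Hairer and H. Shen, \emph{Stochastic quantisation of Yang-Mills-Higgs in 3D}, Invent. Math. 237 (2024), 541--696.

\bibitem{CG} N. Charalambous and L. Gross, \emph{The Yang-Mills heat semigroup on three-manifolds with boundary}, Comm. Math. Phys. 317 (2013), 727--785.

\bibitem{CDP} W.-K. Chen, N. Dafnis and G. Paouris, \emph{Improved H\"older and reverse H\"older inequalities for Gaussian random vectors}, Adv. Math. 280 (2015), 643--689.

\bibitem{CM1} I. Chevyrev and H. Mirsajjadi, \emph{Local well-posedness of subcritical non-linear heat equations with Gaussian initial data}, arXiv:2410.11638.

\bibitem{CM2} I. Chevyrev and H. Mirsajjadi, \emph{Subcritical non-linear heat equations via spectral gap}, arXiv:2608.28317.

\bibitem{GRZ} S. Gabriel, T. Rosati and N. Zygouras, \emph{The Allen-Cahn equation with weakly critical random initial datum}, Probab. Theory Related Fields 192 (2025), 1373--1446.

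\bibitem{GK} K. Gawedzki and A. Kupiainen, \emph{Gross-Neveu model through convergent perturbation expansions}, Comm. Math. Phys. 102 (1985), 1--30.

\bibitem{G} L. Gross, \emph{The Yang-Mills heat equation with finite action}, arXiv:1606.04151.

\bibitem{J} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{Ku} A. Kupiainen, \emph{Renormalization group and stochastic PDEs}, Ann. Henri Poincar\'e 17 (2016), 497--535.

\bibitem{Lu} M. L\"uscher, \emph{Properties and uses of the Wilson flow in lattice QCD}, J. High Energy Phys. 08 (2010), 071.

\bibitem{Ra} J. R\aa de, \emph{On the Yang-Mills heat equation in two and three dimensions}, J. Reine Angew. Math. 431 (1992), 123--163.

\end{thebibliography}

\end{document}
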